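\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcounter{claimno}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{claimno}\noindent(\theclaimno) \emph{#1}\par\medskip}
\newcommand{\slab}[1]{G\langle #1\rangle}
\newcommand{\F}{\mathcal F}

\title[The induced Menger conjecture]{Anticomplete paths and dominated separators:\\ a proof of the induced Menger conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $k$ there is a number $f(k)$ with the following property. If $A$ and $B$ are sets of vertices in a finite graph, then either there are $k$ disjoint $A$--$B$ paths with no edges between them, or there are at most $f(k)$ vertices whose closed neighborhoods together meet every $A$--$B$ path. This is the induced Menger conjecture. It follows that in a theta-free graph, and in particular in an even-hole-free graph, any two non-adjacent vertices are separated by a set dominated by boundedly many other vertices. It also follows that, for fixed $k$, a graph of maximum degree $\Delta$ without $k$ such paths has an $A$--$B$ separator of size linear in $\Delta$.
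\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Throughout, graphs are finite, without loops or parallel edges, and a set of vertices is identified with the subgraph it induces. For $X\subseteq V(G)$, the set $N[X]$ consists of $X$ and all vertices with a neighbor in $X$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. Paths need not be induced. For $A,B\subseteq V(G)$, an \emph{$A$--$B$ path} has its first vertex in $A$ and its last vertex in $B$; it may have only one vertex. A set \emph{separates} $A$ from $B$ if it meets every $A$--$B$ path.

Menger's theorem \cite{Menger} is the basic source of the separators from which tree decompositions are built. It is hard to use in classes defined by forbidden induced subgraphs, because it gives no control over the edges between the paths. For example, a \emph{theta} is a subdivision of $K_{2,3}$, and even-hole-free graphs have no induced theta. This forbids three paths with anticomplete interiors between two non-adjacent vertices, but it does not bound the number of internally disjoint paths.

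Abrishami, Alecu, Chudnovsky, Hajebi and Spirkl \cite{TWX} met this difficulty when they proved a logarithmic bound on the treewidth of even-hole-free graphs with no large clique and no large generalized pyramid. (The last hypothesis was removed in \cite{TWXV}.) A central step in \cite{TWX} shows that if two non-adjacent vertices are joined by many internally disjoint paths, then a nearby vertex is the center of a wheel, and so of a star cutset. That argument depends on the class. The following conjecture, which we know from the work of Gartland and Lokshtanov (see \cite{Gartland}), says that a few stars are the obstruction in every graph.

\begin{conjecture}[Induced Menger conjecture]\label{conj}
For every integer $k\ge1$ there is an integer $f(k)$ such that for every graph $G$ and all $A,B\subseteq V(G)$, either
\begin{itemize}
\item there are $k$ pairwise anticomplete $A$--$B$ paths; or
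\item there is $X\subseteq V(G)$ with $|X|\le f(k)$ such that $N[X]$ separates $A$ from $B$.
\end{itemize}
\end{conjecture}

Complete graphs show that $N[X]$ cannot be replaced by $X$. The published results closest to Conjecture~\ref{conj} either restrict the graph or allow balls of larger radius. Albrechtsen, Huynh, Jacobs, Knappe and Wollan \cite{AHJKW}, and Georgakopoulos and Papasoglu \cite{GP}, showed that one ball of bounded radius suffices when $k=2$. Gartland, Korhonen and Lokshtanov \cite{GKL}, and Hendrey, Norin, Steiner and Turcotte \cite{HNST}, treated graphs of bounded degree and graphs excluding a topological minor, with bounds that depend on the class. For graphs excluding a complete bipartite induced minor, Chudnovsky, Codsi, E~S and Lokshtanov \cite{CCEL} obtained polylogarithmically many balls of logarithmic radius. In the other direction, Nguyen, Scott and Seymour \cite{NSS1,NSS2} showed that if the paths must be at distance at least three, then no bounded number of balls of bounded radius suffices, even for $k=3$.

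Our main result is the following.

\begin{theorem}\label{main}
Conjecture~\ref{conj} is true, with $f(k)\le 2^{2^{O(k)}}$.
\end{theorem}

\subsection{Consequences of the main result}

The first consequence addresses the difficulty described above, and needs no bound on the clique number. The case $k=3$ covers all theta-free graphs.

\begin{theorem}\label{theta}
Let $k\ge3$, let $G$ have no induced subdivision of $K_{2,k}$, and let $u,v$ be distinct non-adjacent vertices. Then there is $X\subseteq V(G)\setminus\{u,v\}$ with $|X|\le f(k)$ such that $N[X]$ meets the interior of every path from $u$ to $v$.
\end{theorem}

The second concerns graphs in which neighborhoods are small.

\begin{theorem}\label{sparse}
Suppose that $G$ does not have $k$ pairwise anticomplete $A$--$B$ paths. If $G$ has maximum degree $\Delta$, then some set of size at most $f(k)(\Delta+1)$ separates $A$ from $B$. If $G$ has no induced $K_{1,d}$, where $d\ge2$, then some set of independence number at most $f(k)(d-1)$ separates $A$ from $B$.
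\end{theorem}

The possibility of a bound linear in $\Delta$ is raised in \cite{GKL}. Theorem~\ref{sparse} confirms it for each fixed $k$, although our dependence on $k$ is much worse than theirs. A duality for graphs with no induced star was sought by Choi and Wiederrecht \cite{CW}; see also Hickingbotham and Joret \cite{HJ}.

\subsection{Proof outline and organization}

Suppose that no small number of neighborhoods separates $A$ from $B$. We find an induced subgraph of maximum degree at most $60$ with many disjoint $A$--$B$ paths, and then apply the bounded-degree theorem. (A reduction to that theorem is also used in \cite{CCEL}.) We add paths one at a time, allowing each vertex to lie on two of them. When a new path would make a degree too large, we delete vertices. There is no bound on the number of deletions, and the main task is to show that afterwards few neighborhoods still cannot separate $A$ from $B$.

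The new path is a shortest augmenting path, for vertex lengths that decay exponentially with the distance from the old paths. Similar rescalings are familiar from geometric group theory \cite{Floyd}. As in the theory of minimum-cost flows, the distances arrange the graph along a line. With our lengths, the deletions in each unit of the line are covered by boundedly many neighborhoods. We prepare this in Sections~\ref{frames} and~\ref{levels}.

The deletions can do two kinds of harm: they can destroy the links between two old paths, and they can detach a large family of paths from all the old paths. Section~\ref{repairs} describes local repairs, and Section~\ref{gates} shows that one repair is enough to reattach a given family. In Section~\ref{global} we schedule the repairs along the line and show that they preserve connectivity. Section~\ref{end} completes the proofs.

\section{Frames}\label{frames}

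Apart from elementary facts about flows \cite{FF}, we use only the following result.

\begin{theorem}[Gartland, Korhonen and Lokshtanov {\cite[Theorem 1]{GKL}}; see also \cite{HNST}]\label{bounded}
Let $G$ have maximum degree at most $\Delta$, let $A,B\subseteq V(G)$, and let $k\ge1$. Either there are $k$ pairwise anticomplete $A$--$B$ paths, or a set of at most $k(\Delta+1)^{\Delta^2+1}$ vertices separates $A$ from $B$.
\end{theorem}

For a family $\F$ of paths in $G$, let $\tau(\F)$ be the least size of a set $X\subseteq V(G)$ such that $N[X]$ meets every member of $\F$. We often use that
\[
\tau(\F_1\cup\F_2)\le\tau(\F_1)+\tau(\F_2).
\]
In particular, discarding the members that meet $N[X]$ lowers $\tau$ by at most $|X|$. With $A$ and $B$ fixed, $\tau(G)$ denotes the value of $\tau$ on the family of all $A$--$B$ paths. For an induced subgraph $G'$, we compute $\tau(G')$ inside $G'$, with $A\cap V(G')$ and $B\cap V(G')$ in place of $A$ and $B$.

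Let $P_1,\dots,P_j$ be $A$--$B$ paths, not necessarily distinct, and let $\Sigma$ be the union of their vertex sets. The \emph{load} of a vertex is the number of indices $i$ for which it lies on $P_i$. These paths form a \emph{frame of order $j$} in $G$ if
\begin{itemize}
\item every vertex has load at most two; and
\item every vertex of $G$ that has load two, or has more than $25$ neighbors in $\Sigma$, has degree at most $60$ in $G$.
\end{itemize}
In particular, every vertex has at most $60$ neighbors in $\Sigma$. Every graph has a frame of order $0$. We will prove:

\begin{theorem}\label{step}
There is an absolute constant $a\ge1$ with the following property. Let $j\ge0$ and $C\ge1$ be integers. If $G$ has a frame of order $j$ and $\tau(G)>(j+C+1)^a$, then some induced subgraph $G'$ of $G$ has a frame of order $j+1$ and satisfies $\tau(G')>C$.
\end{theorem}

In Sections~\ref{levels}--\ref{global} we fix $G,A,B,j,C$ and a frame $P_1,\dots,P_j$ as in Theorem~\ref{step}. We assume that every component of $G$ meets $A\cup B$, since deleting the other components does not change $\tau(G)$. A vertex is \emph{heavy} if its load is two, and \emph{light} otherwise. Neighborhoods and loads refer to $G$ and to this frame.

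\section{Arranging the graph along a line}\label{levels}

The \emph{depth} of a vertex $v$ is its distance from $\Sigma\cup A\cup B$. Put $\omega(v)=2^{-\operatorname{depth}(v)}$. Let $\mathcal D$ be the digraph with nodes $s$, $s'$, and $v^-,v^+$ for each $v\in V(G)$, and with the following arcs.
\begin{itemize}
\item For each light vertex $v$ there is an arc $v^-v^+$ of length $\omega(v)$, called \emph{the arc of $v$}.
\item There are arcs $sv^-$ for $v\in A$, arcs $v^+s'$ for $v\in B$, and arcs $u^+v^-$ and $v^+u^-$ for each edge $uv$.
\item There are arcs $v^+v^-$ for $v\in\Sigma$, and arcs $v^-u^+$ whenever $u$ immediately precedes $v$ on some $P_i$.
\end{itemize}
The arcs in the last two items have length zero.

\begin{lemma}\label{augment}
There is a directed $s$--$s'$ path in $\mathcal D$. If $M$ is the set of vertices whose arcs are used by such a path, then $G$ has $j+1$ $A$--$B$ paths such that each vertex lies on at most as many of them as its load, plus one if the vertex is in $M$.
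\end{lemma}

\begin{proof}
Consider the usual network for $A$--$B$ flows in $G$, with capacity two at every vertex and infinite capacity elsewhere. The frame gives a flow of value $j$. Its residual network is $\mathcal D$, apart from arcs entering $s$ or leaving $s'$. This flow is not maximum, because $\tau(G)>j$ and so no $j$ vertices separate $A$ from $B$. Hence the directed path exists. Augment by one unit along it, decompose the new flow into paths and cycles, and discard the cycles.
\end{proof}

Let $\Lambda$ be the distance from $s$ to $s'$ in $\mathcal D$. For a node $x$, let $\delta(x)$ be the minimum of $\Lambda$ and the distance from $s$ to $x$. The \emph{interval} of $v\in V(G)$ is
\[
I(v)=[\delta(v^-),\delta(v^+)].
\]
Fix a shortest $s$--$s'$ path in $\mathcal D$. Let $J$ be the set of vertices whose arcs it uses, ordered as on that path. All vertices of $J$ are light.

\begin{lemma}\label{intervals}
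The following hold.
\begin{enumerate}[\rm(i)]
\item Each $I(v)$ is non-empty, and adjacent vertices have intersecting intervals. If $v$ is light, then $I(v)$ has length at most $\omega(v)\le1$. If $v\in A$ then $0\in I(v)$, and if $v\in B$ then $\Lambda\in I(v)$.
\item Along each $P_i$, and along $J$, the intervals run from $0$ to $\Lambda$, each ending where the next begins. For $v\in J$, the length of $I(v)$ is exactly $\omega(v)$.
\item Every light vertex has at most four neighbors in $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v\in\Sigma$, then the arc $v^+v^-$ gives $\delta(v^-)\le\delta(v^+)$. Otherwise the same holds because the arc of $v$ is the only arc entering $v^+$. For an edge $uv$ we have $\delta(v^-)\le\delta(u^+)$ and $\delta(u^-)\le\delta(v^+)$, so $I(u)$ meets $I(v)$. The rest of (i) is immediate.

If $u$ immediately precedes $v$ on $P_i$, then $u^+$ and $v^-$ are joined in both directions by arcs of length zero. This gives (ii) for $P_i$. For $J$, it holds because $\delta$ is the distance traveled along the chosen shortest path.

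Let $v$ be light, with neighbors $u_1,\dots,u_m$ in $J$ in this order, where $m\ge3$. The route $u_1^+v^-v^+u_m^-$ has length $\omega(v)$. Hence
\[
\omega(v)\ge\omega(u_2)+\dots+\omega(u_{m-1})\ge(m-2)\omega(v)/2,
\]
and so $m\le4$. This proves Lemma~\ref{intervals}.
\end{proof}

For a closed interval $I$ of length $|I|$, let $\slab{I}$ be the set of vertices whose intervals meet $I$. We write $g\pm r$ for $[g-r,g+r]$. The union of the intervals of a connected set of vertices is an interval. A path \emph{crosses} $I$ if it is contained in $\slab I$ and its intervals cover $I$. Consider a path from a vertex whose interval contains one end of $I$ to a vertex whose interval contains the other end. If no proper subpath has this property, then the path crosses $I$. Consequently, a path that crosses $I$ has subpaths crossing all closed subintervals of $I$.

For every vertex $v$, fix a shortest path from $v$ to $\Sigma\cup A\cup B$. We call it the \emph{descent} of $v$, and its last vertex the \emph{foot}. Every vertex has at most three neighbors on a descent. The vertices of a descent other than the foot lie outside $\Sigma$ and have distinct positive depths. Thus \emph{the union of their intervals has length at most one}.

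If $I(v)$ contains a point $g$ with $2<g<\Lambda-2$, then the descent of $v$ lies in $\slab{g\pm1}$. Its foot is in $\Sigma$, since a vertex of $(A\cup B)\setminus\Sigma$ has its interval in $[0,1]$ or in $[\Lambda-1,\Lambda]$. Whenever the foot is in $\Sigma$, fix an index $i$ such that it lies on $P_i$, and call $i$ the \emph{label} of $v$.

Finally, let
\[
T=\{v\in J:\operatorname{depth}(v)\le2\}\cup\{v\in\Sigma: v\text{ is light and has a neighbor in }J\}.
\]
Every vertex of $T$ is light, has depth at most two, and belongs to $N[J]$.

\begin{lemma}\label{Tsparse}
For every interval $I$ we have $|T\cap\slab I|\le61(4|I|+10)$.
\end{lemma}

\begin{proof}
Extend $I$ by one in each direction to obtain $I'$. The vertices of $J$ of depth at most two have intervals of length at least $1/4$, with disjoint interiors. So at most $4|I'|+2$ of them lie in $\slab{I'}$. Every other vertex of $T\cap\slab I$ is in $\Sigma$ and is adjacent to one of these, and each of these has at most $60$ neighbors in $\Sigma$.
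\end{proof}

\section{Repairs and the next frame}\label{repairs}

Augmenting along $J$ and deleting some vertices of $N[T]$ would give a frame of order $j+1$, but might disconnect most of the graph. We introduce three kinds of \emph{repair}: rungs, stubs and detours. Rungs and stubs protect some vertices from deletion, and detours change the augmenting path. Each repair has a \emph{position} $g$.

\subsection{Rungs}
Let $5<g<\Lambda-5$. A \emph{rung} at $g$ consists of an edge $uv$ with $g\in I(u)\cap I(v)$, together with the descents of $u$ and $v$. Its vertices outside $\Sigma$ are \emph{protected}. Their intervals lie in $g\pm1$.

\subsection{Stubs}
Let $100\le g\le\Lambda-100$. A \emph{stem} at $g$ is either the empty set, or the descent, without its foot, of a vertex $x\in N[T]\setminus\Sigma$ with $I(x)\subseteq g\pm1$. A stem has at most three vertices, each of depth at most three. A \emph{stub} at $g$ consists of a non-empty stem $E_0$ and a vertex $y\notin N[\Sigma]$ with a neighbor in $E_0$. The vertices of $E_0\cup\{y\}$ are \emph{protected}.

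\subsection{Detours}
Again let $100\le g\le\Lambda-100$. Let $E_0$ be a stem at $g$ and let $w\in\{20,40\}$. A \emph{$w$-piece} (for $E_0$) is a component of
\[
\slab{g\pm w}\setminus\bigl(\Sigma\cup N[T\cup E_0]\bigr).
\]
It is \emph{closed} if it is anticomplete to $\Sigma$. A \emph{detour} at $g$ is specified by a quadruple $(E_0,w,K,E_1)$, where
\begin{itemize}
\item $K$ is a closed $w$-piece for $E_0$;
\item $E_1$ is a set of at most four vertices outside $\Sigma$, with intervals in $g\pm25$; and
\item $K\setminus N[E_1]$ contains a path crossing $g\pm w$.
\end{itemize}
It is constructed as follows.

The \emph{trunk} is a shortest path in $K\setminus N[E_1]$ from a vertex whose interval contains $g-w+2$ to a vertex whose interval contains $g+w-2$. It crosses $g\pm(w-2)$.

From each end of the trunk, follow its descent to the first vertex $z$ outside $K$. The part before $z$ is a \emph{leg}. Since $K$ is closed, $z\notin\Sigma$. Since $z\in\slab{g\pm w}$, it follows that $z\in N[T\cup E_0]$. Hence there is a path from $z$ to $J$ with at most six vertices, all light and of depth at most four: it uses $z$, at most three vertices of $E_0$, a vertex of $T$, and a vertex of $J$. Fix such a path and call it a \emph{connector}.

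The \emph{vertices of the detour} are those of the trunk, the two legs and the two connectors. They are all light, and they form a connected set. We record two properties.

\sta{\label{ends}The intervals of one leg and its connector lie in $[g-w-4,g-w+8]$, and those of the other leg and its connector lie in $[g+w-8,g+w+4]$.}

Indeed, the intervals of the first leg and of its vertex $z$ lie in $(g-w+2)\pm1$, and the connector has at most five further vertices. The other end is symmetric.

\sta{\label{private}Every neighbor of a vertex of the trunk or of a leg lies in $(K\cup N[T\cup E_0])\setminus\Sigma$.}

This holds because $K$ is closed, and the intervals of the trunk and legs lie in $g\pm(w-1)$.

\subsection{The graph obtained from a plan}
A \emph{plan} is a set of repairs such that every interval of length $200$ contains the positions of at most two rungs, and the position of each stub or detour is at distance at least $200$ from the positions of all other repairs. Fix a plan. The protected vertices of a repair, the vertices of a detour, and the sets $E_0,E_1$ all have their intervals within distance $45$ of the position of the repair. So a light vertex can be equal or adjacent to such vertices for at most two rungs, or for a single stub or detour, but not for both kinds.

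For each detour, remove from $J$ the vertices strictly between the last vertices of its two connectors. Call a vertex \emph{allowed} if it remains in $J$ or is a vertex of a detour. The stretches removed for different detours are disjoint, and each can be bypassed through the light vertices of its detour. Hence $\mathcal D$ has an $s$--$s'$ path that uses the arc of a vertex only if that vertex is allowed. Choose such a path with as few arcs as possible, and let $M$ be the set of vertices whose arcs it uses. If $u,v\in M$ are adjacent and $u$ comes first, then by minimality the path uses the arc $u^+v^-$. Thus \emph{every vertex of $M$ has at most two neighbors in $M$}.

Let $\Sigma^+$ consist of $\Sigma$, $M$ and the protected vertices. A vertex is \emph{bad} if its degree in $G$ exceeds $60$ and it either belongs to $\Sigma\cap M$ or has more than $25$ neighbors in $\Sigma\cup M$. We \emph{delete} each vertex outside $\Sigma^+$ that is bad or has a bad neighbor in $\Sigma^+$. Let $G'$ be the induced subgraph that remains. Note that $\Sigma^+\subseteq V(G')$, and that all deleted vertices are light.

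Let $Z$ be the union of $T$ and the following sets:
\begin{itemize}
\item for each rung, its vertices of depth one;
\item for each stub, its stem;
\item for each detour, the sets $E_0$ and $E_1$, the two connectors, and the light vertices of $\Sigma$ with a neighbor in a connector.
\end{itemize}
All vertices of $Z$ are light. Each repair contributes a bounded number of them, with intervals within distance $50$ of its position. By Lemma~\ref{Tsparse} and the definition of a plan, there is an absolute integer $c$ such that

\sta{\label{Zsparse}$|Z\cap\slab I|\le c(|I|+1)$ for every plan and every interval $I$.}

\begin{lemma}\label{clean}
For every plan, the following hold.
\begin{enumerate}[\rm(i)]
\item The graph $G'$ has a frame of order $j+1$.
\item Every deleted vertex belongs to $N[Z]$.
\item If the plan has a detour $(E_0,w,K,E_1)$ at $g$, then every deleted vertex in $\slab{g\pm(w-12)}$ has a neighbor on the trunk.
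\end{enumerate}
\end{lemma}

\begin{proof}
By the definition of a frame, a bad vertex is light and has at most $25$ neighbors in $\Sigma$. Therefore every bad vertex belongs to $N[M]$.

For (i), take the $j+1$ paths in $\Sigma\cup M$ given by Lemma~\ref{augment}. Each vertex lies on at most two of them, since the vertices of $M$ are light. It suffices to show that every bad vertex $v$ of $G'$ has degree at most $60$ in $G'$. Both $v$ and all its neighbors in $G'$ belong to $\Sigma^+$. At most $25$ of these neighbors are in $\Sigma$, and at most $12$ are protected. We claim that at most $14$ are in $M$. This is clear if $v\in M$. If $v$ is protected, then it has no neighbor in a detour, and Lemma~\ref{intervals}(iii) applies. If $v\in\Sigma$, then it has at most four neighbors in $J$, at most ten more in connectors, and by \eqref{private} none in a trunk or leg. This proves (i).

Statement (ii) follows at once from the next claim.

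\sta{\label{badplace}Let $v$ be bad. If $v\in\Sigma^+$ then $v\in Z$, and in any case $v\in N[Z]$.}

First let $v\in\Sigma$. Since $v\in N[M]$, it follows from \eqref{private} that $v$ is equal or adjacent to a vertex of $J$ or of a connector. Hence $v\in Z$.

Next let $v\in N[\Sigma]\setminus\Sigma$. Then $v$ has depth at most one and is in no closed piece. If $v\in\Sigma^+$, then $v$ belongs to $J$, a connector, a rung or a stem, and so $v\in Z$. Otherwise, let $u\in M$ be a neighbor of $v$. If $u\in J$, then $u$ has depth at most two, so $u\in T$. If $u$ is in a connector, then $u\in Z$. If $u$ is in a trunk or leg, then $v\in N[T\cup E_0]$ by \eqref{private}.

Finally let $v\notin N[\Sigma]$. Then $v$ has more than $25$ neighbors in $M$, and so $v\notin M$. At most four of them are in $J$, at most ten more are in connectors, and at most six are in legs. So more than three are on the trunk of some detour $(E_0,w,K,E_1)$. In particular $v$ is not protected, and hence $v\notin\Sigma^+$. As the trunk is a shortest path, $v\notin K\setminus N[E_1]$. By \eqref{private}, $v\in N[T\cup E_0\cup E_1]$. This proves \eqref{badplace}.

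\medskip
For (iii), let $u\in\slab{g\pm(w-12)}$ be deleted. There is a bad vertex $v$ such that either $v=u$, or $v\in\Sigma^+$ and $v$ is adjacent to $u$. Then $I(v)\subseteq g\pm(w-10)$. By \eqref{ends} and Lemma~\ref{intervals}(ii), all allowed vertices in $\slab{g\pm(w-10)}$ are on the trunk. Since $v\in N[M]$, it is on the trunk or has a neighbor there, and so $v\notin\Sigma$. It is not protected. It is not in $M$ either, for then it would be on the trunk, with no neighbor in $\Sigma$ and at most two in $M$. Thus $v\notin\Sigma^+$. It follows that $v=u$, and that $u$ has a neighbor on the trunk. This proves Lemma~\ref{clean}.
\end{proof}

\section{Reattaching a family of paths}\label{gates}

We now show that one repair keeps a large part of any given family connected to $\Sigma$. The construction of the stub below is one step of the Gy\'arf\'as path argument \cite{Gyarfas}.

\begin{lemma}\label{gate}
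There is an absolute integer $c_1$ with the following property. Let $100\le g\le\Lambda-100$, and let $\theta\ge1$ be an integer. Let $\F$ be a family of paths with $\tau(\F)\ge c_1\theta$, in which each member $Q$ has a specified subpath $Q^\circ$ crossing $g\pm40$. Then we can choose $\F'\subseteq\F$ with $\tau(\F')\ge\theta$, and choose either no repair, a stub or a detour at $g$, so that the following holds.

Suppose that a plan makes this choice at $g$, and has no other repair at distance less than $200$ from $g$. Then for every $Q\in\F'$ there is a path from $Q^\circ$ to $\Sigma$ in $G'\cap\slab{g\pm50}$.
\end{lemma}

\begin{proof}
A piece $K$ \emph{carries} the members $Q$ with $Q^\circ\subseteq K$. We first treat families that are spread over many pieces.

\sta{\label{spread}Let $E_0$ be a stem at $g$, let $\kappa\ge\theta$, and let $\mathcal H\subseteq\F$ satisfy $\tau(\mathcal H)\ge30\kappa$. Suppose that every member of $\mathcal H$ is carried by a closed $40$-piece for $E_0$, and that the members of $\mathcal H$ carried by any one such piece have $\tau\le\kappa$. Then the conclusion of the lemma holds.}

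For $Q\in\mathcal H$, choose a subpath of $Q^\circ$ crossing $g\pm20$, and let $K(Q)$ be the $20$-piece containing it. This piece is closed. For a vertex $v$, put
\[
\mathcal H_v=\{Q\in\mathcal H: K(Q)\cap N[v]\ne\emptyset\}.
\]

\emph{Case 1: $\tau(\mathcal H_v)\ge2\kappa$ for some vertex $v$ of depth at most four.}
Then $v\notin\Sigma$ and $v\in\slab{g\pm21}$. Let $E_1$ be the descent of $v$ without its foot. It has at most four vertices, with intervals in $g\pm22$. Some member of $\mathcal H$ is disjoint from $N[E_1]$; let $K$ be the $40$-piece carrying it. Choose the detour $(E_0,40,K,E_1)$. Let $\F'$ consist of the members of $\mathcal H_v$ not carried by $K$, so that $\tau(\F')\ge\kappa$.

Let $Q\in\F'$. Both $E_1$ and $K(Q)$ are anticomplete to the trunk and lie in $\slab{g\pm28}$. By Lemma~\ref{clean}(iii), none of their vertices is deleted. The required path is contained in the union of $K(Q)$ and the descent of $v$.

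\emph{Case 2: $\tau(\mathcal H_v)<2\kappa$ for every vertex $v$ of depth at most four.}
Choose $Y\subseteq\slab{g\pm1}$ minimal such that every component of $Y$ meets $\Sigma$, and $N[Y]$ meets $K(Q)$ for every $Q\in\mathcal H$. Such sets exist: in each $K(Q)$ take a vertex whose interval contains $g$, and form the union of their descents. Since the pieces are closed, $Y\not\subseteq\Sigma$.

Let $x\in Y$ be as far as possible from $Y\cap\Sigma$ in the graph $Y$, and put $Y'=Y\setminus\{x\}$. Then $x\notin\Sigma$, the vertex $x$ has a neighbor in $Y'$, and every component of $Y'$ meets $\Sigma$. By minimality, some piece $K=K(Q_0)$ with $Q_0\in\mathcal H$ is anticomplete to $Y'$. So $x\notin K$, while $x$ has a neighbor in $K$. It follows that $x\in N[T\cup E_0]$, and hence $x$ has depth at most four.

Choose the detour $(E_0,20,K,\emptyset)$. Obtain $\F'$ from $\mathcal H$ by discarding $\mathcal H_x$, and discarding $\mathcal H_v$ for each of the at most twelve vertices $v$ of the connectors. Then $\tau(\F')\ge30\kappa-26\kappa\ge\theta$.

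Since $Y'$ is anticomplete to the trunk, Lemma~\ref{clean}(iii) shows that none of its vertices is deleted. Let $Q\in\F'$. The piece $K(Q)$ is anticomplete to $T$, $E_0$, $\Sigma$ and the connectors, and it is far from all other repairs. So it is disjoint from $N[Z]$, and by Lemma~\ref{clean}(ii) none of its vertices is deleted. As $Q\notin\mathcal H_x$, the piece $K(Q)$ meets $N[Y']$. The required path is contained in $K(Q)\cup Y'$. This proves \eqref{spread}.

\medskip
Now discard from $\F$ the members that meet $N[T\cap\slab{g\pm41}]$. By Lemma~\ref{Tsparse}, we can choose $c_1$ so that the remaining members have $\tau\ge1001\theta$. For each remaining $Q$, either $Q^\circ$ meets $\Sigma$, or $Q$ is carried by a $40$-piece for the empty stem.

Let $\F_0$ consist of the remaining members $Q$ such that $Q^\circ$ meets $\Sigma$ or the piece carrying $Q$ is not closed. If $\tau(\F_0)\ge\theta$, choose $\F'=\F_0$ and no repair. By Lemma~\ref{clean}(ii), no vertex of a $40$-piece is deleted, and the conclusion follows. So we may assume that the remaining members carried by closed pieces have $\tau\ge1000\theta$. By \eqref{spread} with $\kappa=33\theta$, we may assume that a single closed piece $K$ carries a family $\F_1$ with $\tau(\F_1)>33\theta$.

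Take a vertex of $K$ whose interval contains $g$, and let $x$ be the first vertex of its descent outside $K$. Then $x\in N[T]\setminus\Sigma$ and $I(x)\subseteq g\pm1$. Let $E_0$ be the stem given by $x$, and let $\mathcal H$ consist of the members of $\F_1$ disjoint from $N[E_0]$. Then $\tau(\mathcal H)\ge30\theta$. These members are carried by components of $K\setminus N[E_0]$, which are closed $40$-pieces for $E_0$. By \eqref{spread} with $\kappa=\theta$, we may assume that one such component $K'$ carries a family $\F'\subseteq\mathcal H$ with $\tau(\F')>\theta$.

Since $K$ is connected and meets $N[E_0]$, some $y\in K\cap N[E_0]$ has a neighbor in $K'$. Then $y\notin E_0$ and $y\notin N[\Sigma]$. Choose the stub formed by $E_0$ and $y$. By Lemma~\ref{clean}(ii), no vertex of $K'$ is deleted. The required paths run through $K'$, $y$ and $E_0$ to $\Sigma$. This proves Lemma~\ref{gate}.
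\end{proof}

\section{Preserving connectivity}\label{global}

We now choose a plan for which $\tau(G')>C$. By Lemma~\ref{clean}(i), this will prove Theorem~\ref{step}. Define
\begin{gather*}
q_0=20000C,\qquad q=q_0(1+j^4),\qquad p=2j(2q+3)+2,\\
L=400(2jp+3),\qquad R=(q+1)L,\qquad \theta=C+1+c(2R+3).
\end{gather*}
These numbers are bounded by polynomials in $j$ and $C$. So we can fix the absolute constant $a\ge1$ of Theorem~\ref{step} in such a way that
\[
C+2qp^2c_1^2\theta\le(j+C+1)^a<\tau(G).
\]

\subsection{The choice of the plan}
The \emph{blocks} are the intervals $[hL,(h+1)L]$ for integers $0\le h\le\Lambda/L$. A block is \emph{interior} if it is contained in $(5,\Lambda-5)$.

We first choose the rungs. A pair $\{i,i'\}$ of distinct labels is \emph{present} in an interior block if there is an edge $uv$ whose ends have labels $i$ and $i'$, such that $I(u)\cap I(v)$ meets the block. Go through the interior blocks from left to right. In each block in which some pair is present, \emph{serve} the present pair that was served least recently, by adding a corresponding rung with its position in the block. Pairs that have never been served take priority, and ties are broken arbitrarily.

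\sta{\label{fair}If a pair is not served during a sequence of consecutive interior blocks, then it is present in at most $j^2$ of them.}

Indeed, during such a sequence each other pair is preferred to it at most once.

\medskip
Next we choose the stubs and detours. A \emph{port} is one of the symbols $A$ and $B$, or a pair $(H,i)$, where $H$ is the closed left or right half of an interior block and $i\in\{1,\dots,j\}$. The \emph{location} of the port is $0$, $\Lambda$, or the midpoint of that block, respectively. An interval of length $2R$ contains the locations of at most $p$ ports. A path \emph{starts at} $A$ or $B$ if its first vertex is in that set. It \emph{starts at} $(H,i)$ if its first vertex has label $i$ and some initial subpath crosses $H$.

Let $(\alpha,\beta)$ be an ordered pair of ports, possibly equal, whose locations differ by at most $R$. Let $\ell$ be the location of $\alpha$. Define $\F(\alpha,\beta)$ to be the family of paths in $\slab{\ell\pm R}$ that start at $\alpha$ and whose reverses start at $\beta$. The pair is \emph{rich} if $\tau(\F(\alpha,\beta))\ge c_1^2\theta$.

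Each half $H$ of an interior block occurs at most $2jp$ times in the entries of rich pairs. Its interior contains $2jp+2$ multiples of $200$, of which at most two are at distance less than $200$ from the position of a rung. Assign one of the others to each occurrence, using distinct positions for distinct occurrences.

For each rich pair $(\alpha,\beta)$, proceed as follows. If $\alpha=(H,i)$, apply Lemma~\ref{gate} to $\F(\alpha,\beta)$ at the assigned position, with $c_1\theta$ in place of $\theta$. Here $Q^\circ$ is chosen inside an initial subpath of $Q$ crossing $H$. If $\beta$ is also of this form, apply the lemma to the resulting family at the position assigned to $\beta$, using the other ends of the paths. Nothing is done for the ports $A$ and $B$. We obtain a family $\F'(\alpha,\beta)\subseteq\F(\alpha,\beta)$ with $\tau(\F'(\alpha,\beta))\ge\theta$.

The rungs and the repairs supplied by Lemma~\ref{gate} form a plan, and the condition on other repairs in that lemma holds at every assigned position. Let $G'$ and $Z$ be obtained from this plan.

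\subsection{Dominated separators after the deletions}

\begin{lemma}\label{robust}
We have $\tau(G')>C$.
\end{lemma}

\begin{proof}
Suppose that $D\subseteq V(G')$ has size at most $C$ and that $S=N[D]$ meets every $A$--$B$ path of $G'$. Call a component of $G'\setminus S$ \emph{red} if it meets $A$, and \emph{blue} otherwise. Every component meeting $B$ is blue. We first extend these colors to the original graph, away from a bounded number of blocks.

Let $S_2$ be the set of heavy vertices of $S$. Then $|S_2|\le61C$ and $|N[S_2]|\le61^2C$. The \emph{critical points} are $0$, $\Lambda$, and the ends of the intervals of the vertices of $D\cup N[S_2]$. A block is \emph{safe} if its distance from every critical point exceeds five. Safe blocks are interior, and at most $4(1+C+61^2C)\le q_0$ blocks are unsafe. A \emph{run} is the union of a maximal sequence of consecutive safe blocks. There are at most $q_0$ runs. For a run $U$, let $U^+$ be obtained by extending $U$ by two in each direction.

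\sta{\label{safe}Let $U$ be a run and let $v\in S\cap\slab{U^+}$. Then $v$ is heavy, the interior of $I(v)$ contains $U^+$, and $v$ has no light neighbor in $\slab{U^+}$.}

A light vertex of $S$ is either in $N[S_2]$, or is equal or adjacent to a light vertex of $D$. So the interval of any light vertex of $S\cup N[S_2]$ lies within distance two of a critical point, and misses $U^+$. This gives the first and third assertions. The second holds because the ends of $I(v)$ are critical. This proves \eqref{safe}.

\medskip
Fix a run $U$. By Lemma~\ref{intervals}(ii), the set $P_i\cap\slab{U^+}$ is a subpath of $P_i$. If it meets $S$, then by \eqref{safe} it consists of a single vertex. Otherwise it is contained in one component of $G'\setminus S$. In that case we say that the label $i$ is \emph{alive} on $U$, and we give it the color of this component.

Let $v\in\slab U\setminus S$. The foot of its descent lies in $\Sigma\cap\slab{U^+}$. The foot either equals $v$ or has a light neighbor in $\slab{U^+}$, and so by \eqref{safe} it is not in $S$. Hence the label of $v$ is alive. We define the \emph{color of $v$ on $U$} to be the color of its label. If $v\in\Sigma$, then this is the color of the component of $G'\setminus S$ containing $v$.

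If two labels are alive on $U$ and their pair is served in a block of $U$, then they have the same color. Indeed, the rung lies in $G'$ and joins the two corresponding subpaths, and by \eqref{safe} its vertices outside $\Sigma$ avoid $S$.

Call a block \emph{dirty} if it is unsafe, or if some pair of labels that are alive and differently colored on its run is present in it. Call the other blocks \emph{clean}. By \eqref{fair}, each run contains at most $j^4$ dirty blocks. So there are at most $q$ dirty blocks in total.

\sta{\label{mono}Let $W$ be a union of consecutive clean blocks, contained in the run $U$. All vertices of a connected subset of $\slab W\setminus S$ have the same color on $U$.}

For adjacent $u,v$ in this set, the intervals $I(u)$, $I(v)$ and $W$ meet pairwise, and so they have a common point. Thus the labels of $u$ and $v$ are equal, or they form a pair that is present in a clean block. This proves \eqref{mono}.

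\medskip
Color the port $A$ red and the port $B$ blue. If $H$ is a half of a clean block and $i$ is alive on its run, give the port $(H,i)$ the color of $i$. The other ports are not colored.

\sta{\label{richpair}Some rich pair consists of a red port and a blue port.}

Consider the pairs $(\alpha,\beta)$ whose locations differ by at most $R$, and in which the location of $\alpha$ is within distance $R$ of a dirty block. There are at most $2qp^2$ of them. For each such pair that is not rich, take fewer than $c_1^2\theta$ vertices whose closed neighborhoods meet all members of $\F(\alpha,\beta)$. Let $D^*$ be the union of these sets with $D$. Then $|D^*|<\tau(G)$, so there is an $A$--$B$ path $v_1\dots v_n$ in $G\setminus N[D^*]$.

Put $t_0=0$ and $t_n=\Lambda$, and choose $t_r\in I(v_r)\cap I(v_{r+1})$ for $0<r<n$. For $r=1,\dots,n$ in turn, move a point monotonically from $t_{r-1}$ to $t_r$, and call $v_r$ the current vertex during this move. The point always lies in the interval of the current vertex. Call the midpoints of clean blocks \emph{checkpoints}. For each move and each checkpoint visited during that move, record the color of the current vertex on the run containing that checkpoint. Also record red at the start and blue at the end.

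Some two consecutive records differ. Let $Q$ be the subpath traversed between them. Meanwhile the point stays in a closed interval whose ends are consecutive among $0$, $\Lambda$ and the checkpoints. This interval has length at most $R$, as there are at most $q$ dirty blocks. It also meets a dirty block: this is clear if it contains $0$ or $\Lambda$, and follows from \eqref{mono} otherwise.

If the first of the two records is the initial one, then $Q$ starts at $A$. Otherwise it was made at the midpoint of a clean block. By \eqref{mono}, the point leaves this block before the second record is made. Until it does so, it stays in one half $H$ of the block. So $Q$ starts at $(H,i)$, where $i$ is the label of its first vertex. In either case $Q$ starts at a port $\alpha$ with the color of the first record. In the same way, the reverse of $Q$ starts at a port $\beta$ with the color of the second record. Thus $Q\in\F(\alpha,\beta)$. Since $Q$ avoids $N[D^*]$, the pair $(\alpha,\beta)$ is rich. This proves \eqref{richpair}.

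\medskip
Let $(\alpha,\beta)$ be as in \eqref{richpair}, and let $\ell$ be the location of $\alpha$. By Lemma~\ref{clean}(ii), the deleted vertices in $\slab{\ell\pm R}$ belong to $N[Z\cap\slab{\ell\pm(R+1)}]$. By \eqref{Zsparse}, the set $Z\cap\slab{\ell\pm(R+1)}$ has size at most $c(2R+3)$. Since
\[
\tau(\F'(\alpha,\beta))\ge\theta>C+c(2R+3),
\]
some $Q\in\F'(\alpha,\beta)$ is contained in $G'\setminus S$. Let $\Gamma$ be the component of $G'\setminus S$ containing $Q$.

We claim that $\Gamma$ has the color of $\alpha$. This is clear if $\alpha$ is $A$ or $B$. Let $\alpha=(H,i)$, and let $U$ be the run containing $H$. By Lemma~\ref{gate}, there is a path $Q'$ in $G'\cap\slab H$ from an initial subpath of $Q$ crossing $H$ to a vertex $z\in\Sigma$. We may assume that $z$ is the only vertex of $Q'$ in $\Sigma$. The other vertices of $Q'$ are light, and $z$ either belongs to $Q$ or has a light neighbor on $Q'$. So by \eqref{safe}, $Q'$ avoids $S$, and hence $z\in\Gamma$. By \eqref{mono}, $z$ has the same color on $U$ as the first vertex of $Q$, which has label $i$. Since $z\in\Sigma$, this is also the color of $\Gamma$, as claimed.

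The same argument at the other end of $Q$ shows that $\Gamma$ has the color of $\beta$, a contradiction. This proves Lemma~\ref{robust}, and with it Theorem~\ref{step}.
\end{proof}

\section{Completing the proofs}\label{end}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $m=2k\cdot61^{3601}+1$. With $a$ as in Theorem~\ref{step}, define $C_m=1$ and
\[
C_j=\lceil(j+C_{j+1}+1)^a\rceil\qquad\text{for } j=m-1,\dots,0.
\]
Put $f(k)=C_0$. Since $m=O(k)$, we have $f(k)\le2^{2^{O(k)}}$.

Suppose that the second outcome of Conjecture~\ref{conj} fails, so that $\tau(G)>C_0$. Starting with the frame of order $0$ and applying Theorem~\ref{step} $m$ times, we obtain an induced subgraph of $G$ with a frame of order $m$. Let $\Sigma$ be the union of its paths. Then $G[\Sigma]$ has maximum degree at most $60$. Every vertex lies on at most two of the paths, so every set separating $A\cap\Sigma$ from $B\cap\Sigma$ in $G[\Sigma]$ has size at least $m/2>k\cdot61^{3601}$. By Theorem~\ref{bounded}, $G[\Sigma]$ has $k$ pairwise anticomplete $A$--$B$ paths. They are also anticomplete in $G$.
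\end{proof}

\begin{proof}[Proof of Theorem~\ref{theta}]
Apply Theorem~\ref{main} to $G\setminus\{u,v\}$, with $A$ and $B$ the sets of neighbors of $u$ and of $v$. Every $A$--$B$ path contains the interior of an induced path from $u$ to $v$. So $k$ pairwise anticomplete $A$--$B$ paths would give an induced subdivision of $K_{2,k}$. The second outcome therefore holds, and gives the set $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sparse}]
Take the separator $N[X]$ given by Theorem~\ref{main}. It is a union of at most $f(k)$ closed neighborhoods. Each has at most $\Delta+1$ vertices in the first case, and independence number at most $d-1$ in the second.
\end{proof}

\end{document}
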